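\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand\br{\mathbb R}
\newcommand\bc{\mathbb C}
\newcommand\g{\mathfrak g}
\newcommand\kg{\mathfrak k}
\newcommand\el{\mathfrak l}
\newcommand\m{\mathfrak m}
\newcommand\n{\mathfrak n}
\newcommand\p{\mathfrak p}
\newcommand\q{\mathfrak q}
\newcommand\f{\mathfrak f}
\newcommand\s{\mathfrak s}
\newcommand\rg{\mathfrak r}
\newcommand\tg{\mathfrak t}
\newcommand\ug{\mathfrak u}
\newcommand\ig{\mathfrak i}
\newcommand\so{\mathfrak{so}}
\newcommand\slr{\mathfrak{sl}_2(\br)}
\newcommand\SL{\widetilde{\mathrm{SL}}_2(\br)}
\newcommand\cA{\mathcal A}
\newcommand\cZ{\mathcal Z}
\newcommand\mm{\mathbf m}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
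\newcommand\<{\langle}
\renewcommand\>{\rangle}
\newcommand\ip{\<\cdot,\cdot\>}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Negative Ricci curvature on Euclidean space]{Homogeneous metrics of negative Ricci curvature on Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the homogeneous spaces $G/K$ diffeomorphic to $\br^n$ which carry an invariant metric of negative Ricci curvature, with no assumption on the group $G$. Outside one family of products with $\SL$ there are exactly two obstructions, one coming from abelian ideals and the other from invariant Killing fields. For that family the answer is given by a sharp quadratic inequality. As a consequence, we list the homogeneous geometries of closed aspherical manifolds of negative Ricci curvature.
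\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

A basic problem of homogeneous geometry is to read off, from the algebraic structure of a space $M=G/K$, which signs the curvature of an invariant metric can have. It is solved for negative sectional curvature \cite{Hei}, for scalar curvature \cite{BB}, and for positive and zero Ricci curvature \cite{Mil,Ber,AK}. Negative Ricci curvature has proved to be much harder.

Throughout the paper, $G$ is a connected Lie group acting almost effectively on $M$ and preserving some Riemannian metric, and $\g\supset\kg$ are the Lie algebras of $G\supset K$. We call $M$, or the pair $(\g,\kg)$, \emph{Ricci negative} if some $G$-invariant metric has $\Ric<0$.

Most of the known results concern Lie groups, that is, the case $\kg=0$. The two starting points are the following theorems.

\begin{theorem}[\cite{Dot,DLM}]\label{t:dlm}
Every Ricci negative unimodular Lie group is semisimple.
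\end{theorem}

\begin{theorem}[\cite{NN}]\label{t:nn}
Let $\g$ be solvable, with nilradical $\n$. If the spectrum of some $\ad_Y$ on $\n$ lies in the open right half-plane, then $G$ is Ricci negative. If $G$ is Ricci negative, then some $\ad_Y$ of positive trace has this property on the centre of $\n$.
\end{theorem}

The gap between these two conditions was closed for Heisenberg nilradicals in \cite{NN} and for filiform nilradicals in \cite{NN,Nik}. In each case the answer is a system of linear inequalities for one element $Y$. The moment map approach proposed in \cite{Nik} was developed in \cite{DL,LW,Gut}. Ricci negative groups which are neither solvable nor semisimple were found in \cite{Wil,ELW}. Recently Li \cite{Li} treated a large class of Levi factors when the radical satisfies the sufficient condition of Theorem~\ref{t:nn}, and showed that a factor $\mathrm{SL}_2(\br)$ can be added to any Ricci negative group. Deng and Li \cite{DLi} proved that a quasi-split semisimple group is Ricci negative unless its Lie algebra is $\slr$ or $\mathfrak{sl}_2(\bc)$. For nontrivial isotropy little is known beyond examples, such as the spaces $\mathrm{SO}_0(n,2)/\mathrm{SO}(n)$, $n\ge2$, of Nikonorov \cite{Nkn}.

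Here we consider all \emph{contractible} homogeneous spaces, or equivalently, those diffeomorphic to $\br^n$. This is the natural class for questions of negative curvature. It consists of exactly those simply connected spaces which have no invariant metric of positive scalar curvature \cite{BB}. It contains the simply connected solvmanifolds, the homogeneous Einstein spaces of negative scalar curvature \cite{BL}, and the universal covers of closed aspherical locally homogeneous manifolds. The Levi factor, the radical and the isotropy algebra can all be nontrivial.

Recall that $G$-invariant vector fields on $M$ correspond to the elements $Z$ of $(\g/\kg)^\kg$, the subspace annihilated by $\kg$. Such a field is Killing if and only if $\ad_Z$ is skew-symmetric on $\g/\kg$, and is divergence-free if and only if $\Tr\ad_Z=0$. We call $M$ \emph{exceptional} if $M=\SL\times M'$, in the sense that $\g=\slr\oplus\g'$ with $\kg\subset\g'$, and $M'$ has no nonzero divergence-free invariant vector field. We allow $M'$ to be a point.

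The principal result of the paper is as follows.

\begin{theorem}\label{t:main}
A contractible, non-exceptional homogeneous space $M=G/K$ is Ricci negative if and only if both of the following conditions hold:
\begin{enumerate}[{\rm (a)}]
\item there is $Y\in\g$ such that $\Tr(\ad_Y)_{|\ig}>0$ for every nonzero abelian ideal $\ig$ of $\g$;
\item no nonzero invariant vector field on $M$ is Killing for all invariant metrics.
\end{enumerate}
\end{theorem}

\begin{remark}
Both conditions are necessary for every homogeneous space. Condition (a) is a finite system of linear inequalities, and is empty when $\g$ is semisimple. The inequalities of \cite{Nik} for the filiform algebras $L_n$ and $Q_n$ are of this form. Condition (b) says that $(\g/\kg)^\kg$ acts faithfully on the $\kg$-invariant quadratic forms on $\g/\kg$. For $\kg=0$ it follows from (a), and the only exceptional space is $\SL$. So (a) alone decides the question for every other contractible Lie group, solvable or not.
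\end{remark}

For exceptional spaces the answer is no longer linear. Note that the invariant vector fields on $M'$ then form a space of dimension at most one.

\begin{theorem}\label{t:exc}
An exceptional space $\SL\times M'$ is Ricci negative if and only if $M'$ has a nonzero invariant vector field $Y$ and an invariant metric with $\Ric<0$ for which the symmetric part $S$ of $\ad_Y$ on $\g'/\kg$ satisfies
\begin{equation}\label{eq:quad}
(\Tr S)^2<2\Tr S^2.
\end{equation}
\end{theorem}

If the isotropy representation of $M'$ is multiplicity free, the eigenvalues of $S$ are the real parts of those of $\ad_Y$, so \eqref{eq:quad} does not depend on the metric. Otherwise it may do so, and Theorem~\ref{t:exc} is then an exact reduction to $M'$ rather than a condition on eigenvalues.

For unimodular groups these theorems give an explicit list.

\begin{theorem}\label{t:uni}
A contractible homogeneous space of a unimodular group is Ricci negative if and only if it is a product of spaces of the following kinds:
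\begin{enumerate}[{\rm (i)}]
\item an irreducible symmetric space of noncompact type;
\item the universal cover of $\mathrm{SO}_0(n,2)/\mathrm{SO}(n)$, $n\ge3$;
\item the universal cover of $\mathrm{SL}_2(\br)^r/\mathrm{SO}(2)$, $r\ge2$, with $\mathrm{SO}(2)$ embedded diagonally;
\item $\SL$,
\end{enumerate}
and it is neither $\SL$ nor the product of one copy of $\SL$ with spaces of kind {\rm(i)}. These are precisely the homogeneous spaces on which closed aspherical locally homogeneous manifolds with $\Ric<0$ are modelled.
\end{theorem}

The proof of Theorem~\ref{t:main} views $M$ as a principal bundle with abelian fibre. We use (a) and the moment map to make the base Ricci negative. We then shrink the fibre and use (b) to break its symmetry. Shrinking a torus while perturbing the metric by the square of its size is a device used for Lie groups in \cite{Li,DLi}. In our setting the isotropy allows only a few perturbations, and we have to show that these few overcome the curvature of the bundle.

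\section{Preliminaries}
\label{s:pre}

\subsection{Ricci tensor}
\label{ss:ricci}

A subalgebra of $\g$ is \emph{compactly embedded} if its adjoint action is skew-symmetric for some inner product on $\g$. A Killing field is determined by its $1$-jet at a point. Hence $\kg$ is compactly embedded and acts faithfully on $\g/\kg$, and the Killing form $B$ is negative definite on $\kg$.

Let $\g=\kg\oplus\m$ with $[\kg,\m]\subset\m$, and let $\ip$ be a $\kg$-invariant inner product on $\m$ with an orthonormal basis $E_i$. Define the mean curvature vector $H\in\m$ by $\<H,X\>=\Tr\ad_X$. By \cite[7.38]{Bes},
\begin{equation}\label{eq:ric}
\begin{split}
\ric(X,X)={}&-\tfrac12B(X,X)-\tfrac12\sum\nolimits_i\|[X,E_i]_\m\|^2\\
&+\tfrac14\sum\nolimits_{i,j}\<[E_i,E_j]_\m,X\>^2-\<[H,X]_\m,X\>.
\end{split}
\end{equation}
For the auxiliary pairs of Lie algebras which appear below, we take \eqref{eq:ric} as the definition.

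Let $C_X$ be the operator $[X,\cdot\,]_\m$ on $\m$, and let $S_X$ be its symmetric part. The norm of an operator is always the Hilbert--Schmidt norm. For a symmetric operator $S$ put
\[
\delta S(X)=\Tr(SC_X)-\<SH,X\>.
\]
The map $\delta$ is $\kg$-equivariant. Suppose $Z\in\m$ satisfies $[Z,\kg]=0$ and $[Z,\m]\subset\m$. This holds for every $Z\in\m^\kg$ if $\m$ is the $B$-orthogonal complement to $\kg$. Then $B(Z,X)=\Tr(C_ZC_X)$ and $\<H,[Z,X]\>=0$, so polarising \eqref{eq:ric} gives
\begin{equation}\label{eq:ricZ}
\ric(Z,X)=-\delta S_Z(X)+\tfrac14\sum_{i,j}\<[E_i,E_j]_\m,Z\>\<[E_i,E_j]_\m,X\>-\tfrac12\<[H,X]_\m,Z\>.
\end{equation}
For $X=Z$ the last term equals $\<S_ZH,Z\>=\|S_Z\|^2-\delta S_Z(Z)$, and therefore
\begin{equation}\label{eq:boch}
2\,\delta S_Z(Z)\ge-\ric(Z,Z).
\end{equation}

We now compute the effect of shrinking an abelian fibre. Suppose that $\g=\el\oplus\q$, where $\el=\kg\oplus\f$ is a subalgebra, $\f$ is central in $\el$, and $[\el,\q]\subset\q$. Fix an $\el$-invariant inner product on $\q$, and let $\ric_0$, $H$ and $\delta$ refer to the pair $(\g,\el)$. Assume that there is an orthogonal decomposition
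\begin{equation}\label{eq:split}
\q=\p\oplus\q',\qquad[\p,\p]\subset\el,\qquad[\q,\q']_\f=0,\qquad H\in\q'.
\end{equation}
Choose an inner product $b$ on $\f$, with an orthonormal basis $F_a$. For $Z\in\f$ put $J_Z=(\ad_Z)_{|\q}$ and $\Omega_Z(X,X')=b([X,X']_\f,Z)$, and let $\|\Omega_Z\|^2=\sum_{i,j}\Omega_Z(E_i,E_j)^2$, summed over an orthonormal basis of $\q$. Denote by $\Sym(\q)^\kg$ the space of symmetric operators on $\q$ commuting with $\kg$. For $\Phi$ in this space put
\[
\Delta\Phi=-\sum\nolimits_a[J_{F_a},[J_{F_a},\Phi]].
\]

\begin{lemma}\label{l:collapse}
The pair $(\g,\kg)$ is Ricci negative if, for some $\Phi\in\Sym(\q)^\kg$, the following quadratic form on $\f\oplus\q$ is negative definite:
\[
Q(Z+X)=\tfrac14\|\Omega_Z\|^2-\tfrac14\|[J_Z,\Phi]\|^2+\delta[J_Z,\Phi](X)+\ric_0(X,X)+\tfrac12\<(\Delta\Phi)X,X\>.
\]
\end{lemma}

\begin{proof}
Give $\m=\f\oplus\q$ the inner product $\varepsilon b\oplus\<(1+\varepsilon\Phi)\cdot,\cdot\>$. The adjoint of $J_Z$ becomes $J_Z^*=-(1+\varepsilon\Phi)^{-1}J_Z(1+\varepsilon\Phi)$. So $S_Z$ vanishes on $\f$ and equals $-\frac\varepsilon2[J_Z,\Phi]+O(\varepsilon^2)$ on $\q$. By \eqref{eq:ricZ},
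\begin{align*}
\ric(Z,Z)&=\tfrac14\varepsilon^2\big(\|\Omega_Z\|^2-\|[J_Z,\Phi]\|^2\big)+O(\varepsilon^3),\\
\ric(Z,X)&=\tfrac12\varepsilon\,\delta[J_Z,\Phi](X)+O(\varepsilon^2),\qquad X\in\q.
\end{align*}
In the second line, the last two terms of \eqref{eq:ricZ} are $O(\varepsilon^2)$ by \eqref{eq:split}.

In $\ric(X,X)$, the terms of \eqref{eq:ric} which do not involve $\f$ tend to $\ric_0(X,X)$, and the $\f$-components of the brackets contribute $O(\varepsilon)$. The remaining terms, with norms taken in the new inner product, add up to
\[
\frac1{2\varepsilon}\sum\nolimits_a\big(\|J_{F_a}^*X\|^2-\|J_{F_a}X\|^2\big)=\tfrac12\<(\Delta\Phi)X,X\>+O(\varepsilon).
\]
Hence the value of $\ric$ on $\varepsilon^{-1}Z+X$ tends to $Q(Z+X)$ as $\varepsilon\to0$.
\end{proof}

\subsection{Contractible homogeneous spaces}
\label{ss:structure}

Let $M=G/K$ be contractible. We may assume $G$ to be simply connected. Denote by $\rg$ and $\n$ the radical and the nilradical of $\g$, and let $\el\supset\kg$ be a maximal compactly embedded subalgebra. Maximal compactly embedded subalgebras are conjugate by inner automorphisms \cite[Chapter~14]{HN}.

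\begin{lemma}\label{l:structure}
There is a Levi subalgebra $\s$ with a Cartan decomposition $\s=\ug\oplus\p$ such that $\el=\ug\oplus\tg_0$, where $\tg_0\subset\rg$ is abelian and commutes with $\s$. Moreover, $[\ug,\ug]\subset\kg$.
\end{lemma}

\begin{proof}
A compact group of automorphisms preserves some Levi subalgebra \cite{Mos}, so we can take $\s$ with $[\el,\s]\subset\s$. For $X=X_\s+X_\rg\in\el$ we get $[X_\rg,\s]\subset\s\cap\rg=0$. The elements $X_\s$ form a compactly embedded subalgebra of $\s$, so they lie in some $\ug$. The elements $X_\rg$ form a solvable quotient $\tg_0$ of $\el$, which must be abelian. The operators $\ad_X$ and $\ad_{X_\s}$ commute and are semisimple with imaginary spectrum, and hence so is their difference. Thus $\ug\oplus\tg_0$ is compactly embedded, and it equals $\el$ by maximality.

The inclusion $K\subset G$ is a homotopy equivalence, so the maximal compact subgroups of $K$ and $G$ have the same dimension. They are simply connected, hence semisimple, and that of $G$ has dimension $\dim[\ug,\ug]$. As $[\kg,\kg]\subset[\el,\el]=[\ug,\ug]$, these algebras coincide.
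\end{proof}

Let $\tg$ be the centre of $\el$ and let $\f$ be a complement to $\kg\cap\tg$ in $\tg$, so that $\el=\kg\oplus\f$. We regard $\f^*$ as the space of linear forms on $\tg$ vanishing on $\kg\cap\tg$. A form $\lambda\in\tg^*$ is a \emph{weight} of an orthogonal $\tg$-module if $\sqrt{-1}\lambda$ is a weight of its complexification.

Write $\p=\bigoplus\p_i$ according to the noncompact simple ideals $\s_i=\ug_i\oplus\p_i$ of $\s$. If $\s_i$ is Hermitian, the centre of $\ug_i$ is spanned by an element $Z_i$ which acts on $\p_i$ as a complex structure. Then $\tg=\tg_0\oplus\bigoplus\br Z_i$, and we denote by $\theta_i\in\tg^*$ the coordinate along $Z_i$.

We equip each $\p_i$ with the Killing form of $\s_i$, divided by $2n$ when $\s_i\cong\so(n,2)$. This includes $\slr=\so(1,2)$. For these ideals $\p_i=\br^n\otimes\br^2$, the element $Z_i$ rotates the second factor, and
\begin{equation}\label{eq:kahler}
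\text{the $Z_i$-component of $[X,X']$ is }\pm\<[Z_i,X],X'\>\quad\text{for }X,X'\in\p_i.
\end{equation}

Call an ideal $\s_i\cong\slr$ \emph{free} if $\theta_i\in\f^*$. By a \emph{block} we mean a set of simple ideals of one of the following types:
\begin{enumerate}[(I)]
\item a single ideal $\so(n,2)$, $n\ge3$, with $\theta_i\in\f^*$; or the free ideal, if there is exactly one;
\item a maximal set of $r\ge2$ non-free ideals $\slr$ whose forms $\theta_i$ agree on $\kg\cap\tg$ up to sign (we choose the signs of the $Z_i$ so that they agree);
\item the set of all free ideals, if there are $r\ge2$ of them.
\end{enumerate}
To a block we attach the space of forms $\sum\xi_i\theta_i$, summed over the block, with the restriction $\sum\xi_i=0$ in type (II). Let $\mathcal E\subset\f^*$ be the direct sum of these spaces.

\begin{lemma}\label{l:weights}
The weights of $\Sym(\p)^\kg$ span $\mathcal E$.
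\end{lemma}

\begin{proof}
The algebra $[\ug_i,\ug_i]\subset\kg$ annihilates no nonzero vector of $\p_i$ unless $\s_i\cong\slr$. So for $i\ne j$ the space $\p_i\otimes\p_j$ contributes only when both ideals are $\slr$. It then contributes those of the forms $\pm\theta_i\pm\theta_j$ which lie in $\f^*$.

The only possible nonzero weights of $\Sym(\p_i)^\kg$ are $\pm2\theta_i$. They occur when $\theta_i\in\f^*$ and the complex $[\ug_i,\ug_i]$-module $\p_i$ has a nonzero invariant symmetric bilinear form. By the classification of Hermitian symmetric spaces \cite[Chapter~X]{Hel}, these modules are $\bc^p\otimes\bc^q$, $S^2\bc^n$ and $\Lambda^2\bc^n$ over special unitary algebras, $\bc^n$ over $\so(n)$, and two modules of dimensions $16$ and $27$ which are not self-dual. The form exists exactly when $\s_i\cong\so(n,2)$; this covers $\mathfrak{sp}(2,\br)$, $\mathfrak{su}(2,2)$ and $\so^*(8)$.
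\end{proof}

\subsection{Moment map}
\label{ss:moment}

Let $V$ be a Euclidean space. Consider tuples $\tau=(\mu,A_1,\dots,A_d)$, where $\mu:\Lambda^2V\to V$ and $A_i:V\to V$ are linear. We use the natural actions of $\mathrm{GL}(V)$ and $\mathfrak{gl}(V)$ on them, and the norm $\|\tau\|^2=\frac14\sum_{i,j}\|\mu(e_i,e_j)\|^2+\sum_i\|A_i\|^2$, with $e_i$ orthonormal. The \emph{moment map} is the symmetric operator $\mm(\tau)$ defined by $\Tr(\mm(\tau)X)=\<X\tau,\tau\>$. If $\mu$ is a nilpotent Lie bracket, then by \eqref{eq:ric} (see also \cite{DL})
\[
\mm(\tau)=\Ric^\mu+\sum\nolimits_i[A_i,A_i^t].
\]

Let $\cA$ be a set of operators closed under transposition, and let $\cZ$ be its centraliser in $\mathrm{GL}(V)$. Let $D\in\cA$ be a symmetric operator commuting with $\cA$. The next lemma is a variant of the criteria of Kempf--Ness \cite{KN} and King \cite{Kin}. It replaces the convexity lemma for tori used in \cite{Nik}.

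\begin{lemma}\label{l:KN}
Suppose that $\mm(g\tau)$ commutes with $\cA$ for all $g\in\cZ$. Suppose also that $\Tr D_{|U}>0$ for every nonzero subspace $U$ invariant under $\cA$, all $A_i$ and all $\mu(v,\cdot)$. Then $\mm(g\tau)<D$ for some $g\in\cZ$.
\end{lemma}

\begin{proof}
For $g\in\cZ$ put $\chi(g)=\sum_\lambda\lambda\log|\det g_{|\ker(D-\lambda)}|$ and
\[
F(g)=\|g\tau\|^2+\Tr(g^tg)-2\chi(g).
\]
By polar decomposition, $F$ takes the same values as the function
\[
f(X)=\|e^{-X}\tau\|^2+\Tr e^{-2X}+2\Tr(DX)
\]
on the symmetric operators $X$ commuting with $\cA$.

For $X\ne0$, the function $f(sX)$ is convex in $s$. It grows exponentially as $s\to+\infty$, unless $X\ge0$ and $e^{-sX}\tau$ stays bounded. In that case, the sum $U_c$ of the eigenspaces of $X$ with eigenvalues at least $c$ is invariant under $\cA$, the $A_i$ and the $\mu(v,\cdot)$. So $\Tr(DX)=\int_0^\infty\Tr D_{|U_c}\,dc>0$. Thus $f$ tends to infinity along every ray. By convexity along rays and compactness of the unit sphere, the set $\{f\le f(0)\}$ is bounded.

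Hence $F$ has a minimum at some $g$. Differentiating $F(e^{sX}g)$ at $s=0$ gives $\mm(g\tau)=D-gg^t$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}
\label{s:proof}

\textbf{Necessity.} Take $\m$ to be $B$-orthogonal to $\kg$, and suppose $\Ric<0$. By \eqref{eq:boch}, $S_Z\ne0$ for every nonzero $Z\in\m^\kg$, which gives (b).

For (a) we use a computation known for Lie groups \cite{Dot,NN}, \cite[Lemma~2.3]{Li}. An abelian ideal $\ig$ lies in the kernel of $B$, and so in $\m$. Let $E_i$ be an orthonormal basis of its orthogonal complement in $\m$. By \eqref{eq:ric}, the trace of $\ric$ over $\ig$ is
\[
\tfrac14\sum\nolimits_{i,j}\|[E_i,E_j]_\ig\|^2-\Tr(\ad_H)_{|\ig}.
\]
So (a) holds with $Y=H$.

\medskip

\textbf{Sufficiency.} We keep the notation of Section~\ref{ss:structure} and assume (a). If $\g$ is semisimple, we put $\g_*=\g_1=\g$ and $\q'=0$, and the next three lemmas are not needed.

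Suppose $\rg\ne0$. Elements of $\s+\tg_0+\n$ have zero trace on every ideal. The algebra $\s\oplus\tg_0$ acts completely reducibly on $\rg$ and trivially on $\rg/\n$. So we can choose the element $Y$ of (a) in $\rg$ and commuting with $\s\oplus\tg_0$. The subspace $\tg_0\cap\n$ is central in $\g$, hence zero by (a). Put
\[
\q'=\br Y\oplus\n,\qquad\g_1=\s\oplus\tg_0\oplus\q'=\el\oplus\p\oplus\q'.
\]
Since $[\g,\g]\subset\s+\n$, this is an ideal of $\g$. It contains $\kg$.

\begin{lemma}\label{l:extend}
If $(\g_1,\kg)$ is Ricci negative, then so is $(\g,\kg)$.
\end{lemma}

\begin{proof}
Let $\m$ be $B$-orthogonal to $\kg$, and fix an inner product with $\ric_1<0$ on $\m_1=\m\cap\g_1$. For $Z\in\m^\kg$, let $S_Z$ denote the symmetric part of $\ad_Z$ on $\m_1$.

We first show that $S_Z=0$ implies $Z\in\g_1$. The algebra $\kg$ acts trivially on $\g/\g_1$, so it acts faithfully on $\m_1$. Thus $\g_1$ is an algebra of Killing fields on its orbit. If $S_Z=0$, the automorphisms $\exp(t\ad_Z)$ preserve the norm of the $1$-jets of these fields, so $\ad_Z$ is semisimple with imaginary spectrum on $\g_1$. The real and the nilpotent parts of $\ad_Z$ are then derivations which map $\g$ to $\g_1$ and vanish on $\g_1$. So they take values in the centre of $\g_1$. This centre is an abelian ideal of $\g$ annihilated by $Y$, and hence is zero. It follows that $\br Z$ is compactly embedded in $\g$. So $Z$ is conjugate to an element of $\el$, and $Z\in\g_1$.

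By \eqref{eq:boch}, the map $X\mapsto\delta S_X$ from $\m_1^\kg$ to $(\m_1^*)^\kg$ is injective, hence bijective. We can therefore choose a complement $\mathfrak c\subset\m^\kg$ to $\m_1$ in $\m$ such that $\delta S_Z=0$ for all $Z\in\mathfrak c$. Declare $\mathfrak c$ orthogonal to $\m_1$, and give it $t$ times a fixed inner product. No bracket has a component in $\mathfrak c$. So by \eqref{eq:ric}, as $t\to\infty$, the value of $\ric$ on $Z+X\in\mathfrak c\oplus\m_1$ tends to
\[
-\|S_Z\|^2-2\,\delta S_Z(X)+\ric_1(X,X)=-\|S_Z\|^2+\ric_1(X,X).
\]
This form is negative definite.
\end{proof}

The next step passes from abelian ideals to arbitrary ones. It adapts the metric proof that tensor products of semistable objects are semistable (compare \cite{Tot}). Write $w(U)$ for the trace of $Y$ on a module $U$.

\begin{lemma}\label{l:ideals}
We have $w(\ig)>0$ for every nonzero ideal $\ig$ of $\g_1$ contained in $\n$.
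\end{lemma}

\begin{proof}
Let $V$ be a $\g$-module such that $w\ge0$ on all its submodules. We claim that $V\otimes V$ has the same property. Let $D$ be the real semisimple part of the action of $Y$ on $V$. Choose a basis of $\g$ consisting of eigenvectors of the real semisimple part of $\ad_Y$, and let $A_i$ be the corresponding operators on $V$. Then $[D,A_i]$ is a multiple of $A_i$, so $\mm=\sum[A_i,A_i^t]$ commutes with $D$ for any inner product which makes $D$ symmetric. For $\varepsilon>0$, Lemma~\ref{l:KN} with $\mu=0$ and $\cA=\{D+\varepsilon\}$ gives such an inner product with $\mm<D+\varepsilon$.

The corresponding operator on $V\otimes V$ is $\mm\otimes1+1\otimes\mm$. Its trace over a submodule $U$ is nonnegative, because $\Tr(\pi[A,A^t])=\|\pi A\|^2-\|\pi A\pi\|^2$ when $\pi$ is the orthogonal projection to an $A$-invariant subspace. So $w(U)+2\varepsilon\dim U\ge0$, and the claim follows as $\varepsilon\to0$.

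Now suppose that some nonzero ideal $\ig\subset\n$ of $\g$ has $w(\ig)\le0$, and take a minimal one. Then $w\le0$ on all quotients of $\ig$, so the claim applies to $V=\ig^*$. As $[\ig,\ig]^*$ is a submodule of $\ig^*\otimes\ig^*$, we get $w([\ig,\ig])\le0$. Since $\ig$ is nilpotent, minimality forces $[\ig,\ig]=0$, contrary to (a). This proves the lemma for ideals of $\g$.

On the ideals of $\g_1$ contained in $\n$, the function $w$ takes finitely many values and satisfies $w(\ig+\ig')+w(\ig\cap\ig')=w(\ig)+w(\ig')$. So among the ideals minimising $w$ there is a largest one, $\ig_0$. Inner automorphisms of $\g$ change $Y$ by elements of $\s+\n$ and so preserve $w$. Hence $\ig_0$ is an ideal of $\g$. As $w(\ig_0)\le w(0)=0$, we obtain $\ig_0=0$.
\end{proof}

Write $(\ad_Y)_{|\n}=D+J+N$, where the summands are the real semisimple, the imaginary semisimple and the nilpotent parts. They are derivations commuting with each other and with $\s\oplus\tg_0$. By the unitary trick, $\n$ has an inner product for which $\p$ and $D$ act symmetrically, while $\el$ and $J$ act skew-symmetrically. Let $\cA$ be the span of all these operators. Let $\tau=(\mu,N)$, where $\mu$ is the bracket of $\n$.

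\begin{lemma}\label{l:degen}
The closure $\mathcal O$ of $\cZ\tau$ contains a point $(\mu_*,0)$ with $\Ric^{\mu_*}<D$.
\end{lemma}

\begin{proof}
Every $\tau'=(\mu',N')\in\mathcal O$ consists of a nilpotent Lie bracket and a nilpotent derivation of it, and is annihilated by $\cA$. For $A\in\cA$ and any operator $X$,
\[
\Tr([\mm(\tau'),A]X)=\<[A,X]\tau',\tau'\>=\<X\tau',A^t\tau'\>=0.
\]
So $\mm(\tau')$ commutes with $\cA$. A subspace invariant under $\cA$, $N$ and $\ad\n$ is an ideal of $\g_1$. By Lemmas~\ref{l:KN} and~\ref{l:ideals}, the subset $\{\mm<D\}$ of $\mathcal O$ is nonempty.

This subset is bounded. Indeed, by Engel's theorem there is an orthonormal basis in which $N'$ and all $\mu'(v,\cdot)$ are strictly lower triangular. Take $X=\diag(3,3^2,3^3,\dots)$ in this basis. Then $\|\tau'\|^2\le\<X\tau',\tau'\>\le\Tr(DX)$, and the right-hand side is bounded independently of the basis.

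Consider $\varphi(\tau')=\Tr\exp\big(k(\mm(\tau')-D)\big)$. For large $k$ this function takes a value less than $1$ on $\mathcal O$, and $\varphi<1$ implies $\mm<D$. So $\varphi$ attains its minimum at some $\tau_*=(\mu_*,N_*)$ with $\mm(\tau_*)<D$.

The operator $X=\exp\big(k(\mm(\tau_*)-D)\big)$ commutes with $\cA$, and the derivative of $\varphi(e^{sX}\tau_*)$ at $s=0$ is $2k\|X\tau_*\|^2$. Hence $X\tau_*=0$. In particular, $N_*$ commutes with $X$, and so with $\mm(\tau_*)=D+k^{-1}\log X$. Since $N_*\tau_*=0$, we find, as in \cite{Heb},
\[
0=\Tr(\mm(\tau_*)[N_*,N_*^t])=\|N_*^t\tau_*\|^2\ge\|[N_*^t,N_*]\|^2.
\]
Thus $N_*$ is both normal and nilpotent, so $N_*=0$.
\end{proof}

Let $\g_*$ be the space $\g_1$ with the bracket on $\n$ replaced by $\mu_*$, and with $Y$ acting on $\n$ by $D+J$. Its bracket is a limit of brackets obtained from that of $\g_1$ by the maps $\mathrm{id}\oplus g$, $g\in\cZ$. These maps fix $\kg$ and commute with its action. Since \eqref{eq:ric} is continuous in the bracket, $(\g_1,\kg)$ is Ricci negative whenever $(\g_*,\kg)$ is. This is the degeneration principle of \cite{NN}.

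Put $\q=\p\oplus\q'$. We make $\p$, $Y$ and $\n$ orthogonal, set $\|Y\|^2=\Tr D$, and multiply the inner product on $\p$ chosen in Section~\ref{ss:structure} by a constant $R>0$. Then $H=Y$ (or $H=0$ if $\g$ is semisimple), and \eqref{eq:split} holds for $\g_*=\el\oplus\q$. By \eqref{eq:ric}, the Ricci operator of $(\g_*,\el)$ is
\begin{equation}\label{eq:base}
-\frac{c_i}R\ \text{ on }\p_i,\qquad-\frac{\Tr D^2}{\Tr D}\ \text{ on }\br Y,\qquad\Ric^{\mu_*}-D\ \text{ on }\n.
\end{equation}
The mixed entries vanish because $\Tr(A\,\mu_*(v,\cdot))=0$ for every derivation $A$ of $\mu_*$, and $\Tr(D(\ad_X)_{|\n})=0$ for $X\in\s=[\s,\s]$. The constants are
\[
c_i=\tfrac12B_{\s_i}(X,X)+\Tr\big((\ad_X)_{|\n}\big)^2>0,
\]
where $X\in\p_i$ is a unit vector for $R=1$. So the operator \eqref{eq:base} is negative definite. For $\s_i\cong\so(n,2)$ we have $c_i\ge n$, with strict inequality if $[\s_i,\n]\ne0$.

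Condition (b) enters only through the following consequence:
\begin{equation}\label{eq:span}
\text{the weights of $\Sym(\q)^\kg$ span $\f^*$.}
\end{equation}
To see this, let $Z\in\f$ commute with $\Sym(\q)^\kg$. On $\q^\kg$ it is a skew-symmetric operator commuting with all symmetric ones, so it annihilates $\q^\kg$. The $\el$-module $\g/\kg$ is the sum of $\q$ and a trivial module. Hence $Z$ annihilates all $\kg$-invariant quadratic forms on $\g/\kg$, and $Z=0$ by (b).

\begin{proposition}\label{p:main}
Assume {\rm(a)} and \eqref{eq:span}. If $\s$ has exactly one free ideal, assume in addition that it acts nontrivially on $\n$. Then $(\g,\kg)$ is Ricci negative.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:extend} and the degeneration principle, it suffices to apply Lemma~\ref{l:collapse} to $\g_*$. We identify the Euclidean $\el$-modules $\q$ for different $R$ by rescaling $\p$.

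\emph{The metric on the fibre.} By \eqref{eq:span}, there are weights $\lambda_1,\dots,\lambda_l$ of $\Sym(\q)^\kg$ which project to a basis of $\f^*/\mathcal E$. If $\lambda_j$ is a weight of $\q^\kg$, then $2\lambda_j$ is again a weight of $\Sym(\q)^\kg$. After finitely many doublings we can therefore assume that no $\lambda_j$ is a weight of $\q^\kg$.

Let $\Phi_j\in\Sym(\q)^\kg$ be a unit vector in the real weight space of $\pm\lambda_j$. The map $\delta$ is $\el$-equivariant, so it vanishes on this weight space for every $R$. Since $\lambda_j\notin\mathcal E$, Lemma~\ref{l:weights} shows that $\<\Phi_j\p,\p\>=0$.

Choose $b$ so that the dual inner product on $\f^*$ equals $\sum\xi_i^2$ on $\mathcal E$, and so that the $\lambda_j$ are orthonormal and orthogonal to $\mathcal E$. On the weight space of $\pm\lambda$, the operator $\Delta$ is multiplication by $\|\lambda\|^2$, and $\|[J_Z,\Phi]\|=|\lambda(Z)|\,\|\Phi\|$.

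\emph{The blocks.} Let $R=1$ for the moment. We construct $\Phi_0\in\Sym(\p)^\kg$ such that
\begin{equation}\label{eq:blocks}
\tfrac12\Delta\Phi_0<\bigoplus\nolimits_ic_i\,\mathrm{id}_{\p_i},\qquad\|[J_Z,\Phi_0]\|^2>\|\Omega_Z\|^2
\end{equation}
for every $Z\ne0$ whose dual form $\xi=b(Z,\cdot)$ lies in $\mathcal E$. For such $Z$, both sides of the second inequality are sums over the blocks. By \eqref{eq:kahler}, an ideal $\so(n,2)$ in a block contributes $2n\xi_i^2$ to $\|\Omega_Z\|^2$. We put $\Phi_0=0$ outside the blocks and treat each block separately. Let $\iota=\diag(1,-1)$, and let $\mathbf 1$ be the $r\times r$ matrix with all entries equal to $1$.

In type (I), take $\Phi_0=s\,(\mathrm{id}\otimes\iota)$ on $\br^n\otimes\br^2$. Its weights are $\pm2\theta_i$, so $\frac12\Delta\Phi_0=2\Phi_0$ and $\|[J_Z,\Phi_0]\|^2=8ns^2\xi_i^2$. Both inequalities hold when $1<2s<c_i$. Such an $s$ exists, since either $n\ge3$ or the ideal acts nontrivially on $\n$.

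In type (II), take $\Phi_0=s\,(\mathrm{id}-\mathbf 1\otimes\mathrm{id})$ on $\br^r\otimes\br^2$, with $s>0$. Its weights are $\theta_i-\theta_j$, $i\ne j$. So $\frac12\Delta\Phi_0=\Phi_0\le s$, and since $\sum\xi_i=0$,
\[
\|[J_Z,\Phi_0]\|^2=2s^2\sum\nolimits_{i\ne j}(\xi_i-\xi_j)^2=4rs^2\sum\nolimits_i\xi_i^2.
\]

In type (III), let $\Phi_0$ have the $2\times2$ entries $-\frac s2\iota$ on the diagonal and $-s(\mathrm{id}+\iota)$ off the diagonal. The weights are $\pm2\theta_i$ and $\pm\theta_i\pm\theta_j$ respectively. Hence $\frac12\Delta\Phi_0=s\big(\mathrm{id}-\mathbf 1\otimes(\mathrm{id}+\iota)\big)\le s$, and
\[
\|[J_Z,\Phi_0]\|^2=2s^2\sum_i\xi_i^2+2s^2\sum_{i\ne j}\big((\xi_i-\xi_j)^2+(\xi_i+\xi_j)^2\big)=2(4r-3)s^2\sum_i\xi_i^2.
\]
In types (II) and (III) we have $r\ge2$ and $c_i\ge1$, so $s=\frac34$ gives \eqref{eq:blocks}.

\emph{The perturbation.} Now let $R$ vary, and put $\Phi=R^{-1}(\Phi_0+L\sum_j\Phi_j)$. For an operator $\Psi$ supported on $\p$ we have $\delta\Psi=0$, because $H\perp\p$ and $[\q,\p]\subset\el+\n$. So $\delta[J_Z,\Phi]=0$, and $\f$ and $\q$ are orthogonal with respect to $Q$.

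Different weight spaces are orthogonal. Hence on $\f$,
\[
4R^2Q(Z)=\|\Omega_Z\|^2_{R=1}-\|[J_Z,\Phi_0]\|^2-L^2\sum\nolimits_j\lambda_j(Z)^2.
\]
The common kernel of the $\lambda_j$ consists of the vectors dual to $\mathcal E$, and there this form is negative definite by \eqref{eq:blocks}. So it is negative definite on all of $\f$ for some large $L$, which does not depend on $R$. Fix such an $L$.

On $\p$, by \eqref{eq:base} and \eqref{eq:blocks}, the form $Q$ is $R^{-1}$ times a fixed negative definite form. On $\q'$ it is a fixed negative definite form plus $O(R^{-1})$. The entries between $\p$ and $\q'$ are $O(R^{-1})$. Thus $Q$ is negative definite for large $R$.
\end{proof}

It remains to deal with a single direct factor $\slr$. For $\kg=0$ and $T=0$, the following lemma is due to Li \cite[Theorem~3.1]{Li}.

\begin{lemma}\label{l:attach}
Let $\g'=\kg\oplus\m'$ carry an invariant inner product with $\Ric'<0$, and let $V\in(\m')^\kg$ be a unit vector. Put $T=\Tr\ad_V$ and $\rho=-\<(\Ric')^{-1}V,V\>$. If $T^2\rho<2$, then $(\slr\oplus\g',\kg)$ is Ricci negative.
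\end{lemma}

\begin{proof}
Rescaling the metric and renormalising $V$ preserves $T^2\rho$, so we can assume that $T^2\le1$ and $\rho<2$. Take a basis of $\slr$ with $[Z,e_1]=e_2$, $[Z,e_2]=-e_1$, $[e_1,e_2]=-Z$, and declare it orthonormal. Apply Lemma~\ref{l:collapse} with $\f=\br Z$, $\p=\br e_1\oplus\br e_2$, $\q'=\m'$ and $\Phi=s(e_1\otimes V+V\otimes e_1)$.

We have $\Delta\Phi=\Phi$, $[J_Z,\Phi]=s(e_2\otimes V+V\otimes e_2)$ and $\delta[J_Z,\Phi]=-sT\<e_2,\cdot\>$. The value of $Q$ on $zZ+x_1e_1+x_2e_2+X$, $X\in\m'$, is therefore
\[
\big(\tfrac12(1-s^2)z^2-sTzx_2-x_2^2\big)+\big(-x_1^2+sx_1\<V,X\>+\ric'(X,X)\big).
\]
Both brackets are negative definite when $2<s^2<4/\rho$.
\end{proof}

We can now finish the proof of Theorem~\ref{t:main}. By Proposition~\ref{p:main}, we may assume that $\s$ has exactly one free ideal and that it acts trivially on $\n$. It then acts trivially on $\rg$, so $\g=\slr\oplus\g'$ with $\kg\subset\g'$.

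The pair $(\g',\kg)$ satisfies (a) and has no free ideals. It also satisfies (b). Indeed, an invariant field which is Killing for all invariant metrics on $M'$ annihilates $(\g'/\kg)^\kg$, and so it is Killing for all invariant metrics on $M$. By Proposition~\ref{p:main}, $M'$ is Ricci negative. As $M$ is not exceptional, Lemma~\ref{l:attach} applies with $T=0$. \qed

\section{Proofs of Theorems~\ref{t:exc} and~\ref{t:uni}}
\label{s:exc}

\begin{proof}[Proof of Theorem~\ref{t:exc}]
If $M'$ has no nonzero invariant vector field, then every invariant metric on $M$ is a product. As $\SL$ is not Ricci negative \cite{Mil}, neither is $M$.

Otherwise the $B$-orthogonal complement to $\kg$ in $\g'$ is $\br Y\oplus\m_1$, where $[\kg,Y]=0$, $\Tr\ad_Y\ne0$, and $\m_1$ is a $\kg$-module with $\m_1^\kg=0$. The subspace $\kg\oplus\m_1$ is the kernel of $\Tr\ad$, so it is an ideal of $\g'$.

\textbf{Sufficiency.} Let $\|Y\|=1$. By $\kg$-invariance, $Y$ is an eigenvector of $\Ric'$, and by \eqref{eq:ric} its eigenvalue is $-\Tr S^2$. So \eqref{eq:quad} is the hypothesis of Lemma~\ref{l:attach}.

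\textbf{Necessity.} Take an invariant metric on $M$ with $\Ric<0$. Then $\m_1$ is orthogonal to $\slr\oplus\br Y$. Scale $Y$ so that a unit normal to $\slr$ in this sum is $e_0=Y+y$, with $y\in\slr$. Give $M'$ the metric with $\|Y\|=1$ and the same inner product on $\m_1$. Put $T=\Tr S\ne0$ and $\sigma=\Tr S^2>0$.

By \eqref{eq:ric}, the Ricci tensors of $M$ and $M'$ agree on $\m_1$. Also $\ric'(Y,Y)=-\sigma$ and $\ric'(Y,\m_1)=0$, so $\Ric'<0$. We suppose that $T^2\ge2\sigma$ and derive a contradiction.

Let $q$ be the restriction of $2\ric$ to $\slr\oplus\br e_0$, and let $A=(\ad_y)_{|\slr}$. We have $H=Te_0$, so by \eqref{eq:ric} the value of $q$ on $X+ce_0$ is
\[
2\ric^{\slr}(X,X)+\|A^tX\|^2-\|AX\|^2-2T\<AX,X\>-4c\Tr(S_XS_y)-2c^2(\|S_y\|^2+\sigma),
\]
where $S_X$ and $S_y$ are taken on $\slr$. By \cite{Mil}, there is an orthonormal basis of $\slr$ with
\[
[e_2,e_3]=b_1e_1,\quad[e_3,e_1]=b_2e_2,\quad[e_1,e_2]=-\gamma e_3,\qquad b_1\ge b_2>0,\quad\gamma>0.
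\]
We scale the metric of $M$ so that $b_1+b_2+\gamma=2$. Put $\alpha=1-b_2$ and $\beta=1-b_1$, so that $\alpha\ge\beta$ and $\gamma=\alpha+\beta$. Write $y=\sum y_ie_i$ and set
\begin{gather*}
d_1=b_2+\gamma=1+\beta,\qquad d_2=b_1+\gamma=1+\alpha,\qquad d_3=\alpha-\beta,\qquad z_i=d_iy_i,\\
k_1=\frac{b_2-\gamma}{d_1}\le k_2=\frac{b_1-\gamma}{d_2},\qquad\eta_1=\frac{b_2^2+b_1\gamma}{d_1},\qquad\eta_2=\frac{b_1^2+b_2\gamma}{d_2},\\
P=k_1z_1^2+k_2z_2^2,\qquad E=\eta_1z_1^2+\eta_2z_2^2,\qquad\zeta=(b_1^2-b_2^2)y_3^2\ge0.
\end{gather*}
Let $n_i=-q_{ii}$, which are positive numbers. The entries of $q$ that we need are
\begin{gather*}
n_1=4\beta-k_2z_2^2-\zeta,\quad n_2=4\alpha-k_1z_1^2+\zeta,\quad n_3=P-4\alpha\beta,\quad n_0=\|z\|^2+2\sigma,\\
q_{13}=\eta_1z_1y_3-Tz_2,\qquad q_{23}=\eta_2z_2y_3+Tz_1,\qquad q_{0i}=-d_iz_i\quad(i=1,2,3).
\end{gather*}

If $\beta\le0$, then $b_1\ge1>\gamma$, which gives $n_1\le0$. So $\beta>0$. From $n_3>0$ we now get $P>4\alpha\beta>0$. Hence $(z_1,z_2)\ne0$ and $k_2>0$, that is, $b_1>\gamma$. The $\eta_i$ are weighted means of $b_1$ and $b_2$, so
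\begin{equation}\label{eq:eta}
b_2\le\eta_i\le b_1<1,\qquad\eta_2\ge\tfrac12(b_1+b_2).
\end{equation}

Put $\kappa=b_2/d_2$. Then $k_2<\kappa<1$, $\kappa\le b_1/d_1$ and $d_3<\gamma$. Therefore
\[
q(y,y)\ge2\ric^{\slr}(y,y)=b_1^2y_1^2+b_2^2y_2^2+\gamma^2y_3^2-\|z\|^2\ge(\kappa^2-1)\|z\|^2.
\]
As $q(y,e_0)=-\|z\|^2$, negativity on the span of $y$ and $e_0$ gives $\|z\|^2<(1-\kappa^2)n_0$. Thus
\begin{equation}\label{eq:T}
T^2\ge2\sigma>\kappa^2n_0.
\end{equation}

Next, let $h_i=\eta_iz_i$, $\nu=n_2h_1^2+n_1h_2^2>0$ and $m=\min(d_1/\eta_1,d_2/\eta_2)$. For the vectors $U=n_2h_1e_1+n_1h_2e_2$ and $V=h_1e_2-h_2e_1$ we have
\[
q(e_3,V)=TE,\qquad-q(e_0,U)\ge m\nu,\qquad q(U,U)\,q(V,V)=n_1n_2(\nu^2-4q_{12}^2h_1^2h_2^2).
\]
Apply the Cauchy--Schwarz inequality for $-q$ to the pairs $e_3,V$ and $e_0,U$, and multiply the results. This gives $T^2m^2E^2\le n_0n_1n_2n_3$. Using \eqref{eq:T} and $16\alpha\beta(P-4\alpha\beta)\le P^2$, we obtain
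\begin{equation}\label{eq:final}
(\kappa mE)^2<\frac{n_1n_2}{16\alpha\beta}\,P^2.
\end{equation}

Suppose first that $\gamma\le b_2$. Then $k_1\ge0$, so $n_1n_2\le(4\beta-\zeta)(4\alpha+\zeta)\le16\alpha\beta$, and \eqref{eq:final} gives $\kappa mE<P$. In this case $\eta_1\le\frac12(b_1+b_2)\le\eta_2$, so $\kappa m\eta_2\ge\kappa>k_2$. Moreover, $k_1=(b_2^2-\gamma^2)/d_1^2\le b_2^2$, so by \eqref{eq:eta}
\[
\kappa m\eta_1=\min(\kappa d_1,\,b_2\eta_1/\eta_2)\ge\min(\kappa,b_2^2)\ge k_1.
\]
Hence $\kappa mE\ge P$, a contradiction.

Now suppose that $\gamma>b_2$. Then $k_1<0$, so $\zeta'=\zeta-k_1z_1^2\ge0$ and
\[
n_1n_2=(4\beta-P-\zeta')(4\alpha+\zeta')\le4\alpha(4\beta-P)<16\alpha\beta\,b_2.
\]
By \eqref{eq:final}, $\kappa mE<\sqrt{b_2}\,P\le\kappa\sqrt{b_2}\,z_2^2$. But \eqref{eq:eta} gives $m\ge1/b_1$ and $\eta_2\ge\sqrt{b_1b_2}$. So $mE\ge m\eta_2z_2^2\ge\sqrt{b_2}\,z_2^2$, again a contradiction.
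\end{proof}

\begin{remark}
Let $M'$ be the hyperbolic space $\br H^n$, $n\ge3$, acted on by the group of orientation-preserving similarities of $\br^{n-1}$. Then \eqref{eq:quad} reads $n-1<2$. So $\SL\times M'$ is not Ricci negative, although (a) and (b) hold.

Both outcomes can occur within one family. Let $\n=\bc^3$ be the complex Heisenberg algebra, let $\kg\cong\br^2$ act by imaginary diagonal derivations, and let $Y$ act by $\diag(1,\lambda,1+\lambda)$, where $-1<\lambda\le1$. Take $\g'=(\kg\oplus\br Y)\ltimes\n$. By Theorem~\ref{t:main}, $M'$ is Ricci negative exactly when $\lambda>-\frac12$. Inequality \eqref{eq:quad} becomes $\lambda^2+3\lambda+1<0$. So $\SL\times M'$ is Ricci negative exactly when
\[
-\tfrac12<\lambda<\tfrac12(\sqrt5-3).
\]
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:uni}]
Let $G$ be unimodular and $M$ Ricci negative. Then (a) holds with $Y=H=0$, so $\g$ is semisimple. It has no compact ideals, as these would lie in $\kg$ by Lemma~\ref{l:structure}. By \eqref{eq:span} and Lemma~\ref{l:weights}, $\f^*=\mathcal E$. So $\kg\cap\tg$ is the annihilator of $\mathcal E$, and the pair $(\g,\kg)$ splits into the blocks and the remaining simple ideals. The remaining ideals give factors of kind (i), and the blocks give factors of kinds (ii)--(iv). The excluded products are exceptional, with $M'$ having no nonzero invariant vector field, so they are ruled out by Theorem~\ref{t:exc}.

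Conversely, Proposition~\ref{p:main} applies to each space of kinds (i)--(iii) and to $\SL^r$ for $r\ge2$. Each space of kind (ii) or (iii) has a nonzero divergence-free invariant vector field, so a single factor $\SL$ can be attached to it by Lemma~\ref{l:attach}. Taking Riemannian products gives the whole list.

Finally, the universal cover of a closed locally homogeneous manifold is homogeneous \cite{Sin}. Its isometry group contains a lattice, so the identity component is unimodular. If the manifold is aspherical and has $\Ric<0$, the cover is therefore in the list. In the other direction, each space in the list covers a space $G/K$ with $G$ adjoint and $K$ compact. By \cite{Bor}, $G$ has a torsion-free cocompact lattice $\Gamma$, and the metric descends to the closed manifold $\Gamma\backslash G/K$.
\end{proof}

We close with a comment on the role of contractibility. It was used only to ensure that the fibre $\el/\kg$ is abelian, so that it has no curvature of its own. Without this assumption, conditions (a) and (b) are not sufficient even for noncompact simple groups. Both hold for $\mathrm{SL}_2(\bc)$, which is not Ricci negative by \cite{DLi}.

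\end{document}
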